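\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Pol}{\mathcal P}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{The optimal slope of homological stability for $SL_n(\F_q)$\\ in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
\begin{quote}
ABSTRACT. For $q=p^r>2$, we prove that the optimal slope of mod $p$ homological stability for $SL_n(\F_q)$ is $1-2/(p(q-1))$. We also find the first positive degree with non-zero cohomology whenever $n$ is congruent to $0$ or $q-1$ modulo $p(q-1)$. The extremal classes are traces of extensions between exterior powers.
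\end{quote}
}

\section{Introduction}

Fix a prime power $q=p^r>2$. Our aim is to prove the following theorem.

\begin{theorem}\label{main}
If $q-1$ does not divide $n$, then $H^i(SL_n(\F_q),\F_p)=0$ for $0<i<n$. If $n=(q-1)a$ with $a\geq1$, then $H^i(SL_n(\F_q),\F_p)=0$ for
$$0<i<d(n):=n-1-\left\lfloor \frac{2(a-1)}{p}\right\rfloor .$$
Moreover, $H^{d(n)}(SL_n(\F_q),\F_p)\neq0$ whenever $a\equiv0$ or $1\pmod p$.
\end{theorem}

\noindent For $p=2$ the last condition holds for every $a$. For all $p$, the theorem determines the slope of homological stability.

\begin{corollary}\label{slope}
Put $s=1-\frac{2}{p(q-1)}$. The map
$$H_i(SL_n(\F_q),\F_p)\to H_i(SL_{n+1}(\F_q),\F_p)$$
is an isomorphism for $i<sn-1+2/p$. It is not injective when $p(q-1)$ divides $n$ and $i=sn$.
\end{corollary}
\begin{proof}
In the first range both groups vanish for $i>0$. In the second case $i=d(n)$, so the source is non-zero. The target vanishes because $q-1$ does not divide $n+1$.
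\end{proof}

The general linear groups behave differently. They have stability of slope at least one, by an argument of Quillen (see \cite{SW}). We will use the following refinement.

\begin{theorem}[Galatius, Kupers, Randal-Williams {\cite[Corollary C]{GKRW}}]\label{gl}
For $q>2$, we have $H^i(GL_n(\F_q),\F_p)=0$ for $0<i<n+r(p-1)-2$.
\end{theorem}

The search for vanishing ranges in the defining characteristic began with Quillen \cite{Q}, and was continued by Friedlander \cite{Fr} and Hiller \cite{H}. Bendel, Nakano and Pillen \cite[(1.1.1), (1.1.2)]{BNP} pose the problem of finding the first non-zero degree for a finite group of Lie type. They solve it for $SL_n(\F_q)$ when $p>n$ and $r=1$, and when $p>2n$. This includes the case $q=p$, $a=1$ of Theorem \ref{main}, but it covers only finitely many $n$ for each $q$.

For fixed $q$ and large $n$, van der Kallen's theorem \cite{vdK} gives stability of slope $1/2$. Lahtinen and Sprehn \cite{LS} construct non-zero classes in degrees linear in $n$. These come from $GL_n(\F_q)$, so by Theorem \ref{gl} their degrees are at least $n$. For $q=2$, where $SL_n(\F_2)=GL_n(\F_2)$, the slope $2/3$ was obtained in \cite{GKRW} and shown to be optimal by Wang \cite{W}. Corollary \ref{slope} gives the optimal slope for all the remaining finite fields. We do not determine the exact first degree for the values of $n$ not covered by the last assertion of Theorem \ref{main}.

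Our vanishing argument combines Quillen's weight method, the filtration of an induced module used in \cite{BNP}, and the $E_\infty$-cells of \cite{cells,GKRW}. That special linear groups might be studied through $E_\infty$-algebras twisted by the determinant was suggested by Bernard \cite{B}. The non-zero classes are built from an Ext computation of Franjou, Friedlander, Scorichenko and Suslin \cite{FFSS}, by adding an action of the group scheme $\alpha_p$ and taking a trace.

\section{Basic results}

Let $k=\overline{\F}_p$, let $V=k^n$, and let $G=GL(V)$, regarded as an algebraic group. Cohomology of a group scheme means rational cohomology, for which we follow Jantzen \cite{J}. For a dominant weight $\lambda=(\lambda_1\geq\cdots\geq\lambda_n)\in\Z^n$, we write $\Delta(\lambda)$ for the Weyl module and $\nabla(\lambda)$ for the induced module. We put $|\lambda|=\sum\lambda_j$. If $F$ raises matrix entries to the $q$th power, then $M^{(r)}$ is the module $M$ with $g$ acting through $F(g)$. In particular, $M^{(r)}=M$ as modules for $GL_n(\F_q)$.

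Shapiro's lemma gives
\begin{equation}\label{shapiro}
H^*(SL_n(\F_q),k)\cong\bigoplus_{j\in\Z/(q-1)}H^*(GL_n(\F_q),{\det}^j).
\end{equation}
Most of these summands vanish below degree $n$.

\begin{lemma}\label{other}
If $j\equiv\pm p^e\pmod{q-1}$ for some $e$, then the $j$th summand of \eqref{shapiro} is isomorphic to $H^*(GL_n(\F_q),\det)$, and it is zero unless $q-1$ divides $n$. Every other summand vanishes in degrees $0<i<n$.
\end{lemma}
\begin{proof}
Field automorphisms and the inverse transpose carry $\det$ to $\det^{\pm p^e}$. Unless $q-1$ divides $n$, the centre acts non-trivially on $\det$. This proves the first statement. The case $j=0$ follows from Theorem \ref{gl}.

For the remaining $j$, restrict to the Borel subgroup, which has index prime to $p$. Its unipotent radical has a central series whose quotients are root groups $\F_q$. Hence every character of the diagonal torus in the $i$th cohomology of the radical is a sum of at most $i$ terms $p^e\beta$, with $\beta$ a root. If the summand is non-zero in degree $i$, such a sum is congruent to $-(j,\ldots,j)$ modulo $q-1$. Since $j\not\equiv0,\pm p^e$, each of the $n$ coordinates is involved in at least two terms. A root involves two coordinates, so $i\geq n$.
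\end{proof}

From now on $n=(q-1)a$, unless we say otherwise.

\begin{definition}
For a dominant weight $\lambda$ with $|\lambda|=a$, let
$$X^i(\lambda)=\Ext^i_G\big(\Delta(\lambda)^{(r)},\nabla(\lambda)\otimes\det\big).$$
\end{definition}

Let $\omega=(1,0,\ldots,0)$, so that $\Delta(\omega)=\nabla(\omega)=V$. The next lemma is the method of \cite[\S2]{BNP}.

\begin{lemma}\label{filtration}
If $X^i(\lambda)=0$ for all $\lambda$, then $H^i(GL_n(\F_q),\det)=0$. For $a=1$, consider the map
$$X^i(\omega)\to H^i(GL_n(\F_q),\det)$$
given by restriction followed by the trace. It is injective if $X^{i-1}(\lambda)=0$ for all $\lambda\neq\omega$, and surjective if $X^i(\lambda)=0$ for all $\lambda\neq\omega$.
\end{lemma}
\begin{proof}
Let $G$ act on $k[G]$ by $(gf)(h)=f(F(g)^{-1}hg)$. By Lang's theorem this module is induced from the trivial module of $GL_n(\F_q)$. Induction from a finite subgroup is exact. Thus restriction and evaluation at $1$ give an isomorphism
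$$H^*(G,k[G]\otimes\det)\cong H^*(GL_n(\F_q),\det).$$
The action of the centre shows that only functions homogeneous of degree $a$ contribute. By the theorem of Donkin and Koppinen \cite[II.4.20]{J}, these have an ascending filtration with one factor $\Hom(\Delta(\lambda)^{(r)},\nabla(\lambda))$ for each $\lambda$ with $|\lambda|=a$.

When $a=1$, the smallest such weight is $\omega$. The first term of the filtration is then $\Hom(V^{(r)},V)$, embedded by $\phi\mapsto(h\mapsto\operatorname{tr}(h\phi))$. The lemma follows from the long exact sequences, since rational cohomology commutes with direct limits.
\end{proof}

We also use the category $\Pol$ of strict polynomial functors \cite{FS}. Write $I$, $S^b$, $\Lambda^b$ and $D^b$ for the identity functor and the symmetric, exterior and divided powers. If $\nu$ is a partition with at most $m$ parts and $\nabla_\nu$ is its Schur functor, then evaluation is an isomorphism
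\begin{equation}\label{evaluation}
\Ext^*_\Pol(M,\nabla_\nu)\cong\Ext^*_{GL_m}(M(k^m),\nabla(\nu))
\end{equation}
for every $M$. Indeed, if $M$ is the Weyl functor of $\mu$, both sides are $k$ in degree zero when $\mu=\nu$, and are zero otherwise. The Weyl functors generate the bounded derived category, so the general case follows.

\begin{theorem}[{\cite[Theorems 1.7 and 4.5]{FFSS}}]\label{ffss}
\textup{(i)} If $A^*$ is $\Lambda^*$ or $D^{*(r)}$, the sum--diagonal adjunction gives
$$\Ext^*_\Pol(A^b,M\otimes M')\cong\bigoplus_{c}\Ext^*_\Pol(A^c,M)\otimes\Ext^*_\Pol(A^{b-c},M'),$$
and likewise with the two arguments of $\Ext$ exchanged.

\textup{(ii)} $\Ext^*_\Pol(I^{(r)},\Lambda^q)$ is one-dimensional, spanned by a class $C_1$ of degree $q-1$. For $b\geq2$, we have $\Ext^*_\Pol(D^{b(r)},\Lambda^{qb})=0$.
\end{theorem}

\begin{lemma}\label{Ca}
There is a class $C_a\in\Ext^{(q-1)a}_\Pol(\Lambda^{a(r)},\Lambda^{qa})$ with the following property. On a direct sum $W_1\oplus\cdots\oplus W_a$, its component from $\bigotimes_jW_j^{(r)}$ to $\bigotimes_j\Lambda^qW_j$ is the external product of $a$ copies of $C_1$.
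\end{lemma}
\begin{proof}
Twist the cobar resolution
$$0\to D^a\to\bigoplus_{0<b<a}D^b\otimes D^{a-b}\to\cdots\to I^{\otimes a}\to\Lambda^a\to0,$$
and apply $\Ext^*_\Pol(-,\Lambda^{qa})$. By Theorem \ref{ffss}, every summand containing a factor $D^b$ with $b\geq2$ contributes zero. We obtain isomorphisms
$$\Ext^*_\Pol(\Lambda^{a(r)},\Lambda^{qa})\cong\Ext^*_\Pol((I^{(r)})^{\otimes a},\Lambda^{qa})\cong\Ext^*_\Pol(I^{(r)},\Lambda^q)^{\otimes a}.$$
Their composite takes a class to the stated component.
\end{proof}

Finally, we recall what we need about $E_\infty$-algebras. These are non-unital algebras in simplicial $k$-modules with an extra grading, called the rank. We write $H_{n,d}$ for homology in rank $n$ and degree $d$.

\begin{theorem}[{\cite[Theorems 11.21 and 14.4, \S10.3]{cells}}]\label{cw}
Let $R$ be an $E_\infty$-algebra concentrated in positive ranks, with $H^{E_1}_{n,d}(R)=0$ for $d<n-1$. Then $H^{E_\infty}_{n,d}(R)=0$ for $d<n-1$. The algebra $R$ has a minimal CW approximation, whose cells form a basis of $H^{E_\infty}_{*,*}(R)$. The skeletal filtration gives a spectral sequence from the homology of the free $E_\infty$-algebra on the cells to $H_{*,*}(R)$.
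\end{theorem}

For odd $p$, the homology of a free $E_\infty$-algebra is a free graded-commutative algebra. Its generators are the cells and certain iterated Dyer--Lashof operations on them; see \cite[Part I]{CLM} and \cite[\S16]{cells}. An operation $\beta^\epsilon Q^t$, with $\epsilon\in\{0,1\}$, takes bidegree $(n,d)$ to $(pn,\,d+2t(p-1)-\epsilon)$. It is zero unless $2t-\epsilon\geq d$.

\section{Proof of Theorem 1}

By Lemma \ref{other}, it is enough to study $H^*(GL_n(\F_q),\det)$ for $n=(q-1)a$. We first bound the degrees in which $X^*(\lambda)$ can be non-zero. This proves the vanishing for $p=2$, and it controls the small values of $a$ for odd $p$. Cells then give the vanishing for all $a$. Lastly, we construct a class in degree $d(n)$ and detect it on a wreath product.

For $\mu\in\Z^n$, put
$$E(\mu)=\sum_j\max(\mu_j-1,0),\qquad N(\mu)=\sum_j\max(-\mu_j,0).$$
Both functions are symmetric and convex. Adding a root to $\mu$ raises each of them by at most one. We also have
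\begin{equation}\label{scale}
E(p\mu)=E(\mu)+(p-1)\big(|\mu|+N(\mu)\big).
\end{equation}

\begin{lemma}\label{weights}
If $X^i(\lambda)\neq0$, then $i\geq n-a+E(\lambda)$. If $p$ is odd, then also $i\geq n-a+N(\lambda)$.
\end{lemma}
\begin{proof}
Put $\nu=\lambda+(1,\ldots,1)$. Let $B$ be the lower triangular subgroup and $B_r$ its $r$th Frobenius kernel. By Kempf vanishing, $X^i(\lambda)=\Ext^i_B(\Delta(\lambda)^{(r)},\nu)$. The Lyndon--Hochschild--Serre spectral sequence for $B_r$ gives a weight $\tau$ with two properties: $q\tau$ is a weight of $H^{i'}(B_r,\nu)$ for some $i'\leq i$, and $\Ext^*_B(\Delta(\lambda),\tau)\neq0$.

By the second property, some $R^t\ind_B^G\tau$ has a composition factor $L(\mu)$ with $\Ext^*_G(\Delta(\lambda),L(\mu))\neq0$. This forces $\lambda\leq\mu$ in the dominance order. By strong linkage \cite[II.6.13]{J}, we have $\mu\leq w(\tau+\rho)-\rho\leq w\tau$ for some permutation $w$. Thus $\lambda$ lies in the convex hull of the permutations of $\tau$, and
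\begin{equation}\label{convex}
E(\lambda)\leq E(\tau),\qquad N(\lambda)\leq N(\tau).
\end{equation}

Next we use the first property. Consider the $r$th Frobenius kernel of a root group. Its cohomology is generated by classes of degree one and weights $p^e\beta$ with $0\leq e<r$, and classes of degree two and weights $p^e\beta$ with $1\leq e\leq r$, where $\beta$ is a root \cite[I.4.27]{J}. Filtering by root groups gives
$$q\tau=\nu+\sigma_0+p\sigma_1+\cdots+p^r\sigma_r,$$
where $\sigma_e$ is a sum of $y_e$ roots and $y_0+\cdots+y_{r-1}+2y_r\leq i$.

Define $\tau_0=\nu$ and $\tau_{e+1}=(\tau_e+\sigma_e)/p$ for $0\leq e<r$. These vectors are integral, $|\tau_e|=p^{r-e}a$, and $\tau=\tau_r+\sigma_r$. By \eqref{scale},
$$y_e\geq E(p\tau_{e+1})-E(\tau_e)=(p-1)\big(p^{r-e-1}a+N(\tau_{e+1})\big)+E(\tau_{e+1})-E(\tau_e).$$
Sum over $e<r$ and use $E(\nu)=a+N(\lambda)$. The result is
$$i\geq n-a-N(\lambda)+(p-1)N(\tau_r)+E(\tau_r)+2y_r.$$
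By \eqref{convex}, we have $N(\tau_r)+y_r\geq N(\lambda)$ and $E(\tau_r)+y_r\geq E(\lambda)$. Using each of these once gives the first bound. If $p\geq3$, using the former twice gives the second.
\end{proof}

Lemmas \ref{filtration} and \ref{weights} show that $H^i(GL_n(\F_q),\det)=0$ for $i<n-a$. For $p=2$ we have $d(n)=n-a$, so this is the required vanishing. For odd $p$ we need more information in low rank.

\begin{lemma}\label{small}
Let $p$ be odd. If $a=1$, then $H^{n-1}(GL_n(\F_q),\det)$ is one-dimensional. If $2\leq a<p/2$, then it is zero.
\end{lemma}
\begin{proof}
Let $1\leq a<p/2$ and suppose that $X^{n-1}(\lambda)\neq0$. We first show that $\lambda=a\omega$. By Lemma \ref{weights}, both $E(\lambda)$ and $N(\lambda)$ are at most $a-1$. This settles the case $a=1$, so let $a\geq2$.

The composition factors of $\Delta(\lambda)^{(r)}$ have highest weights divisible by $p$. By the linkage principle, the multisets $\{\lambda_j+1-j\}$ and $\{-j\}$, for $1\leq j\leq n$, therefore agree modulo $p$. As $n\equiv-a\pmod p$, this says that
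$$\sum_j(z^{\lambda_j+1-j}-z^{1-j})=z^a-1\quad\text{in }\Z[z]/(z^p-1).$$
It follows that
\begin{equation}\label{contents}
\sum_{\lambda_j>0}\ \sum_{c=1}^{\lambda_j}z^{c-j}=1+z+\cdots+z^{a-1}+\sum_{\lambda_j<0}\ \sum_{c=1}^{-\lambda_j}z^{1-j-c},
\end{equation}
because the difference of the two sides is killed by $z-1$ and vanishes at $z=1$.

In the last sum write $j=n-l$. Since $\lambda$ is dominant, $(l+1)c\leq N(\lambda)\leq a-1$. The exponent is congruent to $a+1+l-c$, which lies between $2$ and $2a-2<p-1$. So $z^{-1}$ does not occur on the right of \eqref{contents}, and hence $\lambda_2\leq0$. Now $E(\lambda)=a+N(\lambda)-1$, which forces $N(\lambda)=0$ and $\lambda=a\omega$.

Let $Y$ be the Schur functor of the hook $(a+1,1^{n-1})$. By \eqref{evaluation}, we have $X^*(a\omega)=\Ext^*_\Pol(D^{a(r)},Y)$. The Koszul complex gives a resolution
$$0\to\Lambda^{qa}\to\Lambda^{qa-1}\otimes S^1\to\cdots\to\Lambda^{n}\otimes S^a\to Y\to0.$$
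Since $a<q$, Theorem \ref{ffss}(i) shows that the terms involving $S^1,\ldots,S^a$ contribute nothing. Thus $X^i(a\omega)\cong\Ext^{i+a}_\Pol(D^{a(r)},\Lambda^{qa})$. By Theorem \ref{ffss}(ii), this vanishes for $a\geq2$, and is one-dimensional for $a=1$ and $i=n-1$. Now apply Lemma \ref{filtration}, noting that for $a=1$ all the groups $X^{n-2}(\lambda)$ vanish.
\end{proof}

\begin{proposition}\label{vanishing}
$H^i(GL_n(\F_q),\det)=0$ for $i<d(n)$.
\end{proposition}
\begin{proof}
We may assume that $p$ is odd. For a non-zero finite-dimensional $\F_q$-vector space $U$, put $A(U)=(\Lambda^{\dim U}U)^*\otimes_{\F_q}k$, and put $A(0)=0$. The maps $A(U)\otimes A(U')\to A(U\oplus U')$ make $A$ an associative algebra for Day convolution on the groupoid of vector spaces. Its restriction to even dimensions is a commutative subalgebra.

Take derived pushforwards along the dimension functor, as in \cite[\S3.1]{GKRW}. From $A$ we get an $E_1$-algebra with homology $H_d(GL_m(\F_q),\det^{-1})$ in bidegree $(m,d)$. From the even subalgebra we get an $E_\infty$-algebra $R$. The homology vanishes unless $m$ is divisible by the even number $q-1$, so the two are equivalent as $E_1$-algebras. The group we wish to bound is dual to $H_{n,i}(R)$.

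The $t$th convolution power of $A$, evaluated on $U$, is $A(U)$ tensored with the permutation module on the ordered decompositions of $U$ into $t$ non-zero summands. So the bar complex of $A$ is $A(U)$ tensored with the shifted chain complex of the split building of $U$. By Charney \cite[Theorem 1.1]{C}, this building is a wedge of spheres of dimension $\dim U-2$. Write $St^{E_1}$ for its top reduced homology. As in \cite[\S3.3]{GKRW}, we obtain
$$H^{E_1}_{m,d}(R)\cong H_{d-m+1}\big(GL_m(\F_q),St^{E_1}\otimes{\det}^{-1}\big).$$
Thus Theorem \ref{cw} applies to $R$.

All cells have rank divisible by $q-1$, since $R$ is acyclic in the other ranks. Say that a cell or class of bidegree $((q-1)b,d)$ has \emph{size} $b$ and \emph{defect} $(q-1)b-d$. Both quantities are additive under products, and every cell has defect at most one. The cells of size one form a basis of $H_{q-1,*}(R)$. By Lemma \ref{small}, exactly one of them has defect one. Call it $x$. Its degree $q-2$ is odd, so $x^2=0$ in the homology of the free algebra.

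There is no cell of defect one and size $b$ with $2\leq b<p/2$. Otherwise take one with $b$ least. No Dyer--Lashof operation contributes in size less than $p$, and $x^2=0$. Hence the spectral sequence has no class of size $b$ and defect two, and the cell is a permanent cycle. The resulting homology class is non-zero, since by minimality its image in $E_\infty$-homology is non-zero. This contradicts Lemma \ref{small}.

We claim that every multiplicative generator other than $x$ satisfies
\begin{equation}\label{ratio}
\text{defect}\leq\frac2p\cdot\text{size}.
\end{equation}
We have just proved this for cells. A non-zero Dyer--Lashof operation multiplies the size by $p$ and the degree by at least $p$, so it preserves \eqref{ratio}. It remains to consider a single operation $\beta^\epsilon Q^tx$. Since $q-2$ is odd, we must have $2t\geq q-1$. The degree is then at least
$$(q-2)+(q-1)(p-1)-1=p(q-1)-2.$$
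So this class has size $p$ and defect at most two, which proves the claim.

A non-zero monomial contains $x$ at most once. If it has size $a$, its defect is therefore at most $1+2(a-1)/p$. The spectral sequence now gives the proposition.
\end{proof}

We turn to the non-zero classes, for any $p$. Let $\alpha_p\subset\Ga$ be the first Frobenius kernel. It acts on $k^2=\langle e_0,e_1\rangle$, with $z\in\alpha_p$ fixing $e_1$ and sending $e_0$ to $e_0+ze_1$. This action is normalized by the torus $\Gm$ which scales $e_1$. The torus gives $H^*(\alpha_p,k)$ a grading by \emph{weight}, normalized so that the class $u\in H^1$ of the extension $k^2$ has weight one. For $p=2$, we have $H^*(\alpha_p,k)=k[u]$. For odd $p$, we have $H^*(\alpha_p,k)=\Lambda(u)\otimes k[v]$, where $v$ has degree two and weight $p$ \cite[I.4.27]{J}.

Put $W=V\otimes k^2$. The group $\alpha_p$ acts trivially on $W^{(r)}$. So the inclusion of $V\otimes e_0$ induces a map of $G\times\alpha_p$-modules
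$$\iota:\Lambda^aV^{(r)}\to\Lambda^aW^{(r)}.$$
Since $qa=n+a$, each basis monomial of $\Lambda^{qa}W$ has at least $a$ factors from $V\otimes e_1$. Killing those with more than $a$ gives a map of $G\times\alpha_p$-modules
$$\pi:\Lambda^{qa}W\to\Lambda^n(V\otimes e_0)\otimes\Lambda^a(V\otimes e_1)=\det\otimes\Lambda^aV,$$
where $\alpha_p$ acts trivially on the target.

\begin{definition}
Let
$$c_a=\pi\circ C_a(W)\circ\iota\in\Ext^n_{G\times\alpha_p}(\Lambda^aV^{(r)},\det\otimes\Lambda^aV).$$
Let $\Theta_a\in H^n(GL_n(\F_q)\times\alpha_p,\det)$ be the class obtained by restricting $c_a$ and taking the trace on $\Lambda^aV$.
\end{definition}

The construction is $\Gm$-equivariant. Under the K\"unneth isomorphism, $c_a$ and $\Theta_a$ therefore involve only the weight $a$ part of $H^*(\alpha_p,k)$. In particular, $c_1=c\otimes u$ with $c\in X^{q-2}(\omega)$, and $\Theta_1=\theta\otimes u$ with $\theta\in H^{q-2}(GL_{q-1}(\F_q),\det)$.

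\begin{lemma}\label{theta}
The class $\theta$ is non-zero.
\end{lemma}
\begin{proof}
By Lemmas \ref{filtration} and \ref{weights}, it is enough to show that $c_1\neq0$. Put $V'=V\oplus k$, which has dimension $q$. Let $Z$ be the quotient of $\Lambda^q(V'\otimes k^2)$ by the monomials with at least two factors from $V'\otimes e_1$. As a $GL(V')$-module,
$$Z=\Lambda^qV'\oplus(\Lambda^{q-1}V'\otimes V').$$
The element $z\in\alpha_p$ sends $(y,y')$ to $(y,y'+z\,\partial y)$, where $\partial$ is the comultiplication. The map $\partial$ is injective, and its cokernel is $Y(V')$, where $Y$ is the Schur functor of $(2,1^{q-2})$. This gives an exact sequence of $GL(V')\times\alpha_p$-modules
$$0\to\Lambda^qV'\xrightarrow{\ \partial\ }Z\to\Lambda^qV'\oplus Y(V')\to0.$$
Over the first summand of the quotient, the extension is $\Lambda^qV'\otimes k^2$, with class $u$.

The class $C_1(V'\otimes k^2)\circ\iota$ maps to a class in $\Ext^{q-1}_{GL(V')\times\alpha_p}(V'^{(r)},Z)$. Let $\xi_0$ and $\xi_1$ be its images with values in $\Lambda^qV'$ and $Y(V')$. The class $\xi_0$ has weight zero, so naturality gives $\xi_0=C_1(V')\otimes1$. The connecting map sends $\xi_0$ to $\pm C_1(V')\otimes u$, which is non-zero by \eqref{evaluation}. It sends $\xi_0+\xi_1$ to zero. Hence $\xi_1\neq0$.

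Now take invariants under the torus which scales the last summand of $V'=V\oplus k$. This is an exact functor, and it takes $M(V')$ to $M(V)$ for every strict polynomial functor $M$. So it takes $\xi_1$ to $c_1$. The partition $(2,1^{q-2})$ has $\dim V$ parts. By \eqref{evaluation} and the K\"unneth formula, the functor is therefore an isomorphism on the Ext group containing $\xi_1$. Thus $c_1\neq0$.
\end{proof}

To pass from $\Theta_1$ to $\Theta_a$, we use the tensor power of Steenrod and Evens \cite[Chapters 5 and 6]{E}. Let $S$ be a group of permutations of $a$ letters, of odd order, so that no sign characters occur. Let $H$ be a group scheme and $y\in H^d(H,M)$. Represent $y$ by a map from $k$ to a shifted resolution of $M$, and take the $a$th tensor power of this map. This defines a class
$$P(y)\in H^{da}(H\wr S,M^{\otimes a}).$$
It is natural in $H$ and $M$, it restricts to $y\times\cdots\times y$ on $H^a$, and $P(yy')=\pm P(y)P(y')$.

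If $H$ is finite and $y\neq0$, then multiplication by $P(y)$ embeds $H^*(S,k)$ in $H^*(H\wr S,M^{\otimes a})$. Indeed, by Nakaoka's theorem the latter group is $H^*(S,H^*(H,M)^{\otimes a})$, and the line spanned by $y^{\otimes a}$ is a direct summand of the coefficients.

\begin{lemma}\label{power}
Let $p$ be odd, and let $S=\Z/p$ permute $p$ letters cyclically. The restriction of $P(u)$ to the diagonal subgroup $\alpha_p\times S$ is $v\otimes w$, with $0\neq w\in H^{p-2}(S,k)$.
\end{lemma}
\begin{proof}
The class $u$ extends to a class $\tilde u\in H^1(\Ga,k)$ of weight one. The weight $p$ part of $H^*(\Ga,k)$ is spanned by the Frobenius twist $\tilde u^{(1)}$ and a class $\tilde v$ of degree two. These restrict to $0$ and $v$ on $\alpha_p$. On $\Ga\times S$, we therefore have
$$P(\tilde u)=\tilde u^{(1)}\otimes w'+\tilde v\otimes w$$
for some $w'$ and $w$. On the subgroup $\F_p\subset\Ga$, the class $\tilde u$ restricts to a generator $\bar u$ of $H^1$. By Steenrod's formula for the total power, the component of $P(\bar u)$ in $H^2(\F_p)\otimes H^{p-2}(S)$ is the Bockstein of $\bar u$ tensored with a generator. This is non-zero, so $w\neq0$.
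\end{proof}

\begin{proposition}\label{nonvanishing}
If $a\equiv0$ or $1\pmod p$, then $H^{d(n)}(GL_n(\F_q),\det)\neq0$.
\end{proposition}
\begin{proof}
For odd $p$, write $a=pt+\epsilon$ with $\epsilon\in\{0,1\}$, and let $S\cong(\Z/p)^t$ be generated by $t$ disjoint $p$-cycles. For $p=2$, let $S$ be trivial. The weight $a$ part of $H^*(\alpha_p,k)$ is spanned by $u^\epsilon v^t$ in the first case and by $u^a$ in the second. In both cases this class has degree $n-d(n)$. So it is enough to show that $\Theta_a\neq0$.

Write $V=V_1\oplus\cdots\oplus V_a$ with $V_j=k^{q-1}$, and put $W_j=V_j\otimes k^2$. We restrict $C_a(W)$ to $GL(W_1)\wr S$, and decompose its source and target according to the $S$-orbits of characters of the centre of $GL(W_1)^a$. The summand $\bigotimes_j\Lambda^{b_j}W_j^{(r)}$ has the same character as $\bigotimes_j\Lambda^{qb_j}W_j$. If some $b_j$ is zero, then $\pi$ kills the latter summand, because a monomial not killed by $\pi$ contains a whole basis of $V\otimes e_0$. Only the component with all $b_j=1$ remains.

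That component is $P(C_1(W_1))$. Indeed, by Lemma \ref{Ca} the two classes agree on $GL(W_1)^a$. By \eqref{evaluation}, Theorem \ref{ffss}(ii) and the K\"unneth formula, the Ext groups from $\bigotimes W_j^{(r)}$ to $\bigotimes\Lambda^qW_j$ over $GL(W_1)^a$ vanish below degree $n$. Hence restriction from the wreath product is injective in degree $n$.

On this component, $\iota$ and $\pi$ are, up to sign, the tensor products of the corresponding maps for the $V_j$. So on $(GL(V_1)\wr S)\times\alpha_p$, the class $c_a$ is $\pm P(c_1)$ on the direct summand $V_1\otimes\cdots\otimes V_a$ of $\Lambda^aV$, extended by zero. Taking traces gives
$$\Theta_a=\pm P(\Theta_1)=\pm P(\theta)P(u)\quad\text{on }(GL_{q-1}(\F_q)\wr S)\times\alpha_p.$$
For $p=2$ this class is $(\theta\times\cdots\times\theta)\otimes u^a$. For odd $p$, Lemma \ref{power} shows that it is
$$\pm\big(P(\theta)\cdot(w\times\cdots\times w)\big)\otimes u^\epsilon v^t,$$
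with $t$ factors $w$. Since $\theta\neq0$ by Lemma \ref{theta}, the class is non-zero in both cases.
\end{proof}

Since $d(n)<n$, Lemma \ref{other} and Proposition \ref{vanishing} give the vanishing of every summand of \eqref{shapiro} in the stated ranges. Proposition \ref{nonvanishing} gives a non-zero summand in degree $d(n)$. Extending coefficients from $\F_p$ to $k$ does not change dimensions, so Theorem \ref{main} follows. \qed

\section{Appendix}

The table lists the optimal slope for small $q$, with the first three pairs $(n,d(n))$ for which Theorem \ref{main} gives the exact first non-zero degree.

\begin{center}
\begin{tabular}{c|c|ccc}
$q$ & slope & $a=1$ & $a=p$ & $a=p+1$\\ \hline
$3$ & $2/3$ & $(2,1)$ & $(6,4)$ & $(8,5)$\\
$4$ & $2/3$ & $(3,2)$ & $(6,4)$ & $(9,6)$\\
$5$ & $9/10$ & $(4,3)$ & $(20,18)$ & $(24,21)$\\
$7$ & $20/21$ & $(6,5)$ & $(42,40)$ & $(48,45)$\\
$8$ & $6/7$ & $(7,6)$ & $(14,12)$ & $(21,18)$\\
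$9$ & $11/12$ & $(8,7)$ & $(24,22)$ & $(32,29)$
\end{tabular}
\end{center}

For $q=3$, the class $\theta$ corresponds to the abelianization $\Z/3$ of $SL_2(\F_3)$. For $q=4$, it comes from the exceptional Schur multiplier of $SL_3(\F_4)$. These two classical exceptions are thus the first members of infinite families, each of which forces the slope $2/3$.

\end{document}
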